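# The Calderón and Gel'fand problems for non-self-adjoint operators of Laplace type

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension at least three, the Dirichlet-to-Neumann map on an arbitrary boundary patch determines every smooth second-order elliptic system with real scalar principal symbol, up to the natural gauge. The manifold and the bundle are unknown, and the lower-order coefficients are arbitrary complex matrices. We deduce uniqueness in Gel'fand's problem for non-self-adjoint and damped wave equations, in dimension at least two and with no geometric control condition. We also show that a single measurement on one patch determines the order and, up to gauge, all coefficients of a time-fractional convection–diffusion equation.

## 1. Results

All manifolds, bundles and coefficients are $C^\infty$. An operator on a complex vector bundle of rank $N$ is *of Laplace type* if locally
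$$P=g^{ab}\partial_a\partial_b+b^a\partial_a+c,$$
where $g$ is a Riemannian metric and $b^a,c$ are arbitrary complex $N\times N$ matrices.

A *system* $(M,E,P,\mathcal N)$ consists of a compact connected $d$-manifold $M$ with nonempty boundary, a bundle $E$, an operator $P$ of Laplace type on $E$, and a boundary operator locally of the form $\mathcal N=\partial_\nu+\beta$. Here $\nu$ is the outer unit normal and $\beta$ is any matrix function.

Two systems *share a patch* $\Gamma$ if nonempty open subsets of their boundaries, and the bundles over them, are identified. If the Dirichlet problem is uniquely solvable, put
$$\Lambda\phi=\mathcal Nu^\phi|_\Gamma,\qquad Pu^\phi=0,\quad u^\phi|_{\partial M}=\phi\in C_c^\infty(\Gamma;E).$$

An *equivalence* is a map $Ju=\kappa\,(u\circ F)$, where $F:M_2\to M_1$ is a diffeomorphism and $\kappa:F^*E_1\to E_2$ is a bundle isomorphism, such that
$$P_2J=\gamma JP_1$$
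for a positive function $\gamma$. Thus $F$ is conformal, and it is an isometry if $\gamma=1$. The equivalence *fixes* $\Gamma$ if $F=\mathrm{id}$, $\kappa=I$ and $\mathcal N_2J=\mathcal N_1$ on $\Gamma$.

**Theorem 1 (Calderón problem).** Let $d\ge3$, and let two systems with uniquely solvable Dirichlet problems share a patch $\Gamma$. Then $\Lambda_1=\Lambda_2$ if and only if there is an equivalence fixing $\Gamma$. This equivalence is unique.

For an endomorphism $\sigma$ of $E$, the *response operator* sends $\phi\in C_c^\infty((0,\infty)\times\Gamma;E)$ to $\mathcal Nu|_{(0,\infty)\times\Gamma}$. Here $\partial_t^2u+\sigma\partial_tu=Pu$, with boundary value $\phi$ and zero initial data.

**Theorem 2 (Gel'fand problem).** Let $d\ge2$. Two systems sharing $\Gamma$, with dampings $\sigma_1,\sigma_2$, have the same response operator if and only if there is an equivalence fixing $\Gamma$ with $\gamma=1$ and $\sigma_2J=J\sigma_1$.

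Next we use a smooth variant of the input of [AS, KLLY]. Fix $0=t_0<t_1<\cdots\to T_0<\infty$. Choose sections $\eta_k$ with dense span in $C_c^\infty(\Gamma;E)$, and nonzero functions $0\le\zeta_k\in C_c^\infty((t_{2k-2},t_{2k-1}))$ so small that $\Phi=\sum_k\zeta_k(t)\eta_k(x)$ converges in $C^\infty$. For $\alpha\in(0,2)$, let $u$ solve the Caputo equation $\partial_t^\alpha u=Pu$ with boundary value $\Phi$ and zero initial data.

**Theorem 3 (one measurement).** Let $d\ge2$. Consider two systems sharing $\Gamma$, orders $\alpha_j\in(0,2)$, and smooth positive functions $m_j$ on $\Gamma$. Then
$$m_1\mathcal N_1u_1=m_2\mathcal N_2u_2\quad\text{on }(0,T_0)\times\Gamma$$
if and only if $\alpha_1=\alpha_2$, $m_1=m_2$, and there is an equivalence fixing $\Gamma$ with $\gamma=1$.

The "if" statements are immediate. For smooth coefficients and overlapping input and observation sets, Theorem 3 answers Problem 1.1 of Kian, Li, Liu and Yamamoto [KLLY]; see §8.

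### Previous results

*Calderón problem.* OpenAI recently proved uniqueness from one patch for the Laplace–Beltrami operator [O1]. They also recovered a metric together with a unitary connection on the trivial rank-two bundle [O2]. Scalar Schrödinger operators are treated in [CJLT], and in the analytic category in [CLLT]. Earlier results for complex first-order terms or general smooth systems assume a special known geometry [DKSU, C]. Theorem 1 removes self-adjointness. It allows drifts, non-unitary connections and complex matrix potentials, in every rank and on an unknown bundle.

*Gel'fand problem.* The self-adjoint problem was solved by Belishev and Kurylev [BK], using Tataru's theorem [Ta]. Unitary connections were treated in [KOP]. For non-self-adjoint operators and for damping, Kurylev and Lassas [KL1, KL2] proved uniqueness under the Bardos–Lebeau–Rauch geometric control condition. The results of [KKLO] also use controllability or convexity. Theorem 2 has no geometric hypothesis.

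*One measurement.* In [KLLY] the convection term is recovered in a Euclidean domain from data on the whole boundary, while on manifolds the operator is self-adjoint. Kian [K] also recovers sources and an obstacle. Theorem 3 recovers a drift together with an unknown manifold and metric, from any patch.

Our results require smooth coefficients, whereas [KLLY] allows rough ones. Theorem 2 uses all positive times.

### Method and credit

The plan of §§4–6 is that of [O1, O2]. One continues a mixed Green kernel, uses it to transfer solutions, bounds the transfer on shrinking spheres by comparing raising and lowering operators (cf. [PSU]), and bootstraps. The real-trace normalization of coordinates also appears in [O2]. We use no theorem of those papers, and prove each step in a form that needs no symmetry, energy or positivity. The main devices are the two-sided weighted inverses of Lemma 5, the commutator estimate of Lemma 9, and the trace cancellation in §6. The globalization uses the embedding idea of [LaU, LLS], as in [O1].

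## 2. Standard tools

We write $P^t$ for the transpose of $P$. It is again of Laplace type.

**Carleman estimate** [H, §8.3]. Let $Q$ be of Laplace type. Suppose that on a compact coordinate region $d\phi\neq0$ and
$$\operatorname{Hess}_g\phi(X,X)+\operatorname{Hess}_g\phi(X',X')>0\tag{2.1}$$
for $X=\nabla\phi/|\nabla\phi|$ and all unit $X'\perp X$. Then, for large $\tau$ and test functions $v$ in the region,
$$\tau^{3/2}\|e^{\tau\phi}v\|+\tau^{1/2}\|e^{\tau\phi}\nabla v\|\le C\|e^{\tau\phi}Qv\|.$$
Matrix lower-order terms are absorbed by the left side. The constants are stable under small perturbations of $Q$.

This gives unique continuation (UC) from open sets and from Cauchy data. It also gives, for solutions in a connected open set $\Omega$, a ball $\Omega'\Subset\Omega$ and a compact $L\subset\Omega$,
$$\sup_L|v|\le C\|v\|_{L^2(\Omega')}^{\vartheta}\|v\|_{L^2(\Omega)}^{1-\vartheta}\tag{2.2}$$
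for some $\vartheta\in(0,1)$. By the three-ball inequality, any prescribed $\vartheta<1$ is allowed if $L$ is a sufficiently small neighbourhood of $\overline{\Omega'}$. These statements are uniform for $Q$ near $\Delta$.

**Elliptic theory** [T]. The Dirichlet problem has index zero. For $d\ge3$, the kernel of its inverse $G$ is smooth off the diagonal and locally $O(|x-y|^{2-d})$. The map from the boundary value of a solution to the boundary value of a first derivative is a classical pseudodifferential operator of order one with scalar principal symbol. It depends smoothly on parameters in the coefficients.

**Lemma 4.** Let $O\Subset M^\circ$ and $\Gamma'\subset\partial M$ be nonempty and open.

(a) The 1-jets of $Gf$, $f\in C_c^\infty(O)$, at finitely many distinct interior points are arbitrary. The same holds for $u^\phi$, $\phi\in C_c^\infty(\Gamma')$.

(b) The traces $\partial_\nu Gf$, $f\in C_c^\infty(O)$, are dense in $C^\infty(\partial M;E)$.

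*Proof.* (a) Let $\mu$ be an annihilating distribution of order at most one supported at the points, and put $v=G^t\mu$. In the first case $v=0$ on $O$. In the second, $v$ has zero Cauchy data on $\Gamma'$. By UC, $v$ is supported at the points. If $v\ne0$, then $\mu=P^tv$ has order at least two. Hence $\mu=0$.

(b) Let $\mu$ be an annihilating boundary distribution. By Green's formula, the solution of $P^tv=0$ with boundary value $\mu$ vanishes on $O$. Hence $v=0$ and $\mu=0$. ∎

## 3. Continuation of product solutions

Let $Q_1,Q_2$ be of Laplace type. They act on $\mathbb C^N\otimes\mathbb C^N$-valued functions of $(x,y)$, with $Q_1$ acting on $x$ and one tensor factor, and $Q_2$ on $y$ and the other. Thus they commute. A *product solution* satisfies $Q_1K=Q_2K=0$. Product solutions are smooth and obey UC, because $Q_1+Q_2$ is of Laplace type.

The next two lemmas follow the pattern of Ehrenpreis's proof of Hartogs' theorem.

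**Lemma 5.** Let $\ell_j$ be smooth real functions on closed balls $\overline\Omega_j$. Suppose that for large $\tau$,
$$\|e^{\pm\tau\ell_j}v\|\le Ce^{\epsilon\tau}\|e^{\pm\tau\ell_j}Qv\|,\qquad v\in C_c^\infty(\Omega_j),\quad Q\in\{Q_j,Q_j^t\}.\tag{3.1}$$
Put $\ell=\ell_1(x)+\ell_2(y)$, and let $t\le t'$. Let $f_1,f_2\in C_c^\infty(\Omega_1\times\Omega_2)$ be supported in $\{\ell\le t'\}$ and satisfy $Q_2f_1=Q_1f_2$ on $\{\ell>t\}$.

Then there is $u$ on $\{\ell>t+3\epsilon\}$ with $Q_ju=f_j$ for $j=1,2$, with $\|u\|_{L^2}\le C\|f\|_{H^2}$, and with $u=0$ on $\{\ell>t'+3\epsilon\}$.

*Proof.* Work first in $L^2(\Omega_j,e^{2\tau\ell_j})$. By (3.1) and duality, $Q_j$ has a right inverse $R$ of norm $O(e^{\epsilon\tau})$. Let $\Pi$ be the orthogonal projection onto the closure of $Q_jC_c^\infty$. The map $Q_jv\mapsto v$ extends to an operator $L$ on that closure, with the same bound. Put
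$$S_{j,\tau}=L\Pi+R(1-\Pi).$$
This has norm $O(e^{\epsilon\tau})$, satisfies $Q_jS_{j,\tau}=I$, and satisfies $S_{j,\tau}Q_j=I$ on test functions.

Operators in different variables commute, so
$$S_{1,\tau}f_1-S_{2,\tau'}f_2=S_{1,\tau}S_{2,\tau'}(Q_2f_1-Q_1f_2).$$
For $|\tau-\tau'|\le1$, the right side is $O(e^{-\epsilon\tau}\|f\|_{H^2})$ in $L^2(\{\ell>t+3\epsilon\})$. Hence $S_{1,\tau}f_1$ and $S_{2,\tau}f_2$ converge there to a common limit $u$, which solves both equations and obeys the stated bound. Finally, $S_{1,\tau}f_1\to0$ on $\{\ell>t'+3\epsilon\}$. ∎

**Lemma 6.** Suppose $\rho(x_0,y_0)=0$, with $d_x\rho$ and $d_y\rho$ nonzero there. Let $\hat g_j$ be conformal to the metric of $Q_j$. Suppose that at this point, for some $k_0$ and all $(X,X')\ne0$,
$$\operatorname{Hess}_{\hat g_1\oplus\hat g_2}\rho\,\big((X,X'),(X,X')\big)>k_0\big(|X_\perp|^2-|X_\parallel|^2+|X'_\perp|^2-|X'_\parallel|^2\big).$$
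The components are taken relative to $\nabla_x\rho$ and $\nabla_y\rho$. Then a product solution defined on the side $\{\rho>0\}$ near this point extends to a neighbourhood of the point.

*Proof.* Multiply $Q_j$ by a positive function so that its metric is $\hat g_j$, and use normal coordinates $Z=(x,y)$ centred at the point. Put
$$\ell_1=d_x\rho(0)\cdot x+\tfrac{k_0}2(|x_\perp|^2-|x_\parallel|^2),$$
and define $\ell_2$ likewise. Then $\rho\ge\ell+c|Z|^2$ near $0$, with $c>0$.

The weights $\pm\ell_j+c|\cdot|^2/100$ satisfy (2.1) on balls of small radius $\varrho$. Hence (3.1) holds with $\epsilon=c\varrho^2/100$. Put $b=c\varrho^2/8$, so that $3\epsilon<b/2$.

Choose $\chi$ equal to $0$ where $\ell+c|Z|^2\le b$ and to $1$ where $\ell+c|Z|^2\ge2b$. Choose $\zeta(\ell)$ equal to $0$ for $\ell\le-2b$ and to $1$ for $\ell\ge-b$. The functions $f_j=\zeta(\ell)Q_j(\chi K)$ are supported in $|Z|^2\le\varrho^2/2$. Lemma 5 applies with $t=-b$ and $t'=2b$.

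Then $\chi K-u$ is a product solution on $\{\ell>-b/2\}$, and it equals $K$ on $\{\ell>3b\}$. For small $\varrho$, the open segment from $0$ in the direction $\nabla\ell(0)$ reaches the latter set within $\{\ell>0\}$. By UC along this segment, $\chi K-u=K$ on the side $\{\rho>0\}$ near $0$. ∎

## 4. The local theorem and the transfer operator

**Theorem 7.** Let $d\ge3$, and let $P_1,P_2$ be of Laplace type near $0\in\mathbb R^d$. Let $G_j(y,x)$ be kernels that are smooth off the diagonal and $O(|x-y|^{2-d})$, with $P_jG_jf=G_jP_jf=f$ for test functions $f$. Put $H=\{x_d<0\}$. Suppose that near $0$, $P_1=P_2$ on $H$ and $G_1=G_2$ on $H\times H$.

Then there is an equivalence between neighbourhoods of $0$. It is the identity on an open subset of $H$ whose closure contains $0$.

The proof occupies §§4–6.

Make $g_1(0)=I$ by a linear change of coordinates preserving $H$. Dilate by $\delta$, so that the coefficients become $g(\delta x),\delta b(\delta x),\delta^2c(\delta x)$ and the kernels become $\delta^{d-2}G_j(\delta y,\delta x)$. On compact sets the operators depend smoothly on $\delta\ge0$ and equal $\Delta$ at $\delta=0$. Translate so that the base point is $o=(0,\dots,0,1)$ and $H=\{x_d<1\}$.

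From now on $Q_1=P_1^t$ acts in $x$ and $Q_2=P_2$ acts in $y$. In this section "uniform" means independent of small $\delta$.

### 4.1. Continuation from the cross

Off the diagonal, put $K=G_1$ if $y\in H$ and $K=G_2$ if $x\in H$. This is a product solution. We claim that for some $c>0$ it extends, with uniform bounds, to any given compact part of
$$\mathcal W=\{x\ne y:\ \min(x_d-1,\,y_d-1)<c|x-y|\}$$
once $\delta$ is small. We use a common-basis expansion, as in [Z, O1].

Fix $x_0\in\partial H$. Put $\Omega_1=B(x_0,1/4)$, $\Omega_2=\{1/2<|y-x_0|<4\}$ and $L=\{1<|y-x_0|<3\}$. Let $\Omega_1'\subset H$ be the ball of radius $1/20$ tangent to $\partial H$ at $x_0$. Let $\Omega_2'\Subset L\cap H$ be a ball.

Restriction of $L^2(\Omega_1)$ solutions of $Q_1v=0$ to $\Omega_1'$ is injective and smoothing. Let $v_i$ be an orthonormal basis of singular vectors. The singular values $\sigma_i>0$ decay faster than any power of $i$, uniformly. Define
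$$c_i(y)=\sigma_i^{-2}\int_{\Omega_1'}G_2(y,x)\overline{v_i(x)}\,dx .$$
These solve $P_2c_i=0$ and are $O(\sigma_i^{-1})$ on $\Omega_2$. For $y\in\Omega_2'$ they are the coefficients of $G_1(y,\cdot)$ in the basis $v_i$, so there they are $O(1)$.

By (2.2), $|c_i|\le C\sigma_i^{\vartheta-1}$ on $L$ for some $\vartheta>0$. Also by (2.2), $|v_i|\le C\sigma_i^{1-\vartheta/2}$ on $B(x_0,2c)$ if $c$ is small. So $\sum c_i(y)\otimes v_i(x)$ converges to a uniformly bounded product solution on $B(x_0,2c)\times L$. It equals $G_1$ for $y\in\Omega_2'$. By UC in $y$, it equals $G_2$ for $x\in H$.

The same $c$ works for all centres $x_0$ and all scales in any bounded range, once $\delta$ is small. For fixed $y$ these extensions agree, because a nonempty intersection of two balls centred on $\partial H$ is convex and meets $H$. They cover $\{x_d-1<c|x-y|\}$.

Exchanging the variables covers $\{y_d-1<c|x-y|\}$. The two extensions agree on the overlap by UC: translating $x$ and $y$ downward together stays in the overlap and reaches $H\times H$. This proves the claim.

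### 4.2. Continuation up to a thin tube

Apply the inversion $x\mapsto x^*=x/|x|^2$ and the Kelvin transform to the operators and kernels, keeping their names. The operators still depend smoothly on $\delta$ and equal $\Delta$ at $\delta=0$, now on compact subsets of $\mathbb R^d\setminus\{0\}$. The point $o$ is fixed, and the image of $H$ contains $\{|x|>1\}$. Since $|x^*-y^*|=|x-y|/(|x||y|)$, the image of $\mathcal W$ contains all pairs of distinct nonzero points outside
$$\Sigma=\{|x|,|y|\le1,\ \ c|x-y|\le\min(|x|,|y|)\}.$$

Fix a small $\eta>0$. We claim that for small $\delta$ there is a locally uniformly bounded product solution on
$$\{1/5<|y|<2,\ \ \eta<|x-y|<1/10\}\tag{4.1}$$
that equals $G_1$ for $|y|>1$.

For a unit vector $\omega$, put $\ell=\omega\cdot(x-y)$. The set $\Sigma\cap\{\ell\ge\eta/8\}$ is compact and avoids $x=0$ and $y=0$. Choose $\chi$ equal to $1$ near it and compactly supported in $\{0<|x|,|y|<3/2\}$. Put
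$$f_j=-\zeta(\ell)[Q_j,\chi]K,$$
where $\zeta=0$ for $\ell\le\eta/8$ and $\zeta=1$ for $\ell\ge\eta/4$.

Modify the operators in a tiny ball about $0$, away from these supports, so that they are defined and close to $\Delta$ on $B(0,10)$. For small $\epsilon'$ and then small $\delta$, the weights $\pm\omega\cdot x+\epsilon'|x|^2$ satisfy (2.1). So (3.1) holds uniformly with $\epsilon=\eta/12$.

Lemma 5, with $t=\eta/4$ and $t'=3$, gives $u$ on $\{\ell>\eta/2\}$ vanishing for $\ell>4$. By UC, $u$ vanishes on the connected set $\{\ell>\eta/2,\ |y|>3/2\}$. Therefore $(1-\chi)K-u$ is a product solution on
$$\{1/5<|y|<2,\ \ |x-y|<1/10,\ \ \omega\cdot(x-y)>\eta/2\}$$
and equals $G_1$ for $|y|>3/2$.

In the variables $(y,x-y)$, each of these sets is an annulus times a convex set. By UC the solutions agree on overlaps and equal $G_1$ for $|y|>1$. Finitely many $\omega$ cover (4.1), which proves the claim. From now on $K$ denotes this kernel.

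### 4.3. Transfer and normalization

For a solution of $P_1u=0$, define
$$Tu(y)=\int K(y,x)\,P_1(\chi u)(x)\,dx.\tag{4.2}$$
Here $\chi=1$ near the hole about $y$ in which $K(y,\cdot)$ is undefined, and $\chi$ is supported where $u$ is defined and inside the outer boundary of the shell.

Since $Q_1K=0$, the choice of $\chi$ is immaterial. Keeping $\chi$ fixed while $y$ varies slightly shows that $P_2Tu=0$. For $|y|>1$ we have $Tu=u$.

For each $\mathbb C^N$-valued harmonic polynomial $p$ of degree at most two, let $u_p$ solve $P_1u_p=0$ in $\{1/10<|x|<3\}$ with boundary value $p$. As $\delta\to0$, $u_p\to p$ smoothly. Also $Tu_p\to p$ in $C^\infty_{\rm loc}$, because the family is bounded and every limit is harmonic and equals $p$ for $|y|>1$.

For small $\delta$, the $u_p$ with $p$ affine are parametrized by their 1-jets at any point $x$. So there are unique matrices $\kappa(y,x)$ and $a^l(y,x)$ with
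$$Tu_p(y)=\kappa\,[\,u_p(x)+a^l\partial_lu_p(x)\,]\qquad(p\text{ affine}).$$
As $\delta\to0$, $\kappa\to I$ and $a^l\to(y-x)^lI$ smoothly. The implicit function theorem solves the $d$ real equations $\operatorname{Re}\operatorname{tr}a^l(y,x)=0$ by $x=F(y)$, with $F\to\mathrm{id}$ smoothly. For $|y|>1$ we have $F=\mathrm{id}$ and $\kappa=I$.

Transport $P_2$, $K$ and $T$ by this change of coordinates and gauge, leaving $P_1$ unchanged. Let $e_1,\dots,e_d$ be the $g_1$-orthonormal frame given by the columns of $\mathsf e=(g_1^{ab})^{1/2}$. Multiply $P_2$ by a positive function to obtain
$$P_2=\sum(\delta_{jl}+h_{jl})e_je_l+\text{lower-order terms},\qquad\sum h_{jj}=0,$$
with $h$ real and symmetric.

On a neighbourhood of the closure of $Y=\{1/4<|y|<1.03\}$ we now have
$$Tu_p=u_p+a^l\partial_lu_p\quad(p\text{ affine}),\qquad\operatorname{Re}\operatorname{tr}a^l=0.\tag{4.3}$$
The kernel is defined for $2\eta<|x-y|<1/20$. We still have $P_2\to\Delta$ and $Tu_p\to p$ smoothly. Nothing has changed on $|y|>1$, so $h=0$ there. It remains to prove $P_1=P_2$ near $o$ for one small $\delta$.

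## 5. Shrinking the tube

### 5.1. The radii

Put $s=1.01|y|^2$ and $\pi_k(s)=1+s+\dots+s^k$. Interpolate linearly in $k$ to define $\pi_\lambda$ for real $\lambda\ge1$. For a large constant $A$, set
$$\psi=A\pi_\lambda(s),\qquad r=r_\lambda=e^{-\psi},\qquad q=A\pi_\lambda'(s).$$

Near $\overline Y$ we have $s<1.1$. Comparing coefficients gives $\pi_k^{(i)}\le i!\,\pi_k^{i+1}$ and $\pi_k''\le2(\pi_k')^2$. Hence, for small $\delta$ and with constants independent of $A$ and $\lambda$,
$$A\le q\le C\psi^2,\qquad|\nabla\psi|\asymp q,\qquad\operatorname{Hess}\psi\ge qI,\qquad|\partial^\beta\psi|\le C_\beta\psi^{|\beta|+1}.\tag{5.1}$$
For integer $\lambda$ we also have
$$\operatorname{tr}\operatorname{Hess}\psi\le Cq^2/A.\tag{5.2}$$
Here the Hessian may be either the $g_1$-Hessian or $\psi_{jl}=\frac12(e_je_l+e_le_j)\psi$.

Thus differentiating a power of $r$ costs only powers of $\log(1/r)$. Since $\pi_{k+1}=\pi_k+s^{k+1}=1+s\pi_k$, we also have
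$$r_k^{1.2}\le r_{k+1}\le r_k\qquad(k\ge10).\tag{5.3}$$

On $\{s>1\}$, which is a neighbourhood of $o$, we have $r_k\to0$. On $|y|\le0.9$ we have $r_\lambda\ge e^{-6A}$ for all $\lambda$. We fix $A$ first, then $\eta=e^{-6A}/10$, and take $\delta$ small last. No choice depends on $k$.

Throughout this section we assume, for an integer $k\ge1$,
$$|\partial^\beta h|\le r_k^{3/2}\quad\text{on }Y,\qquad|\beta|\le5.\tag{$H_k$}$$

### 5.2. Continuation of the kernel

Let $\hat d_\lambda$ be the distance of $\hat g_1=r_\lambda^{-2}g_1$. Use coordinates $z$ defined by $x=y+r(y)\mathsf e(y)z$. For large $A$, (5.1) makes $\hat g_1$ as close as we wish to the Euclidean metric in $C^5(|z|\le3)$. So $\hat d_\lambda$ is smooth near the level $1/2$, and $\{\hat d_\lambda(\cdot,y)=1/2\}$ is a nearly round sphere in $1/3<|z|<2/3$. Put
$$\mathcal O_\lambda=\{y\in Y,\ \ |x-y|<1/20,\ \ \hat d_\lambda(x,y)>1/2\}.$$
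The kernel is already defined on $\mathcal O_1$.

**Lemma 8.** Under $(H_k)$, $K$ extends from $\mathcal O_1$ to a product solution on $\mathcal O_k$.

*Proof.* The slices of $\mathcal O_\lambda$ at fixed $y$ are connected, so extensions are unique. For $\lambda>1$, $\mathcal O_\lambda$ is the union of the $\mathcal O_{\lambda'}$ with $\lambda'<\lambda$. It therefore suffices to pass from $\lambda<k$ to a slightly larger value.

For $|y|<0.9$ the kernel of §4 provides the extension, and for $|y|>1$ the kernel $G_1$ does. Consider the compact set $\{\hat d_\lambda=1/2,\ 3/4\le|y|\le1.01\}$.

On a plane with $g_1$-orthonormal basis $X,X'$, the sectional curvature of $\hat g_1$ is
$$r^2\big[\sec_{g_1}-\operatorname{Hess}\psi(X,X)-\operatorname{Hess}\psi(X',X')+(X\psi)^2+(X'\psi)^2-|\nabla\psi|^2\big]\le-r^2 .$$
Let $\mathcal J$ be the normal Jacobi field with end values $X_\perp,X'_\perp$ along the geodesic from $x$ to $y$. The second variation formula gives
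$$\operatorname{Hess}_{\hat g_1\oplus\hat g_1}\hat d_\lambda\ \ge\int\big(|\mathcal J'|^2+r^2|\mathcal J|^2\big)\ \ge\ c\,r(y)^2\big(|X_\perp|^2+|X'_\perp|^2\big).$$

Replace the second metric by $\hat g_2=r^{-2}g_2$. Norms and angles change by $O(|h|)$. The difference of the two connections has $\hat g_1$-norm at most
$$Cr(|\nabla h|+q|h|)\le Cq\,r^{5/2}.$$
For large $A$ this is an arbitrarily small multiple of $r^2$. So Lemma 6 applies to $\rho=\hat d_\lambda-1/2$ with $k_0=cr(y)^2/2$.

Take the local extensions on finitely many product boxes in a collar of the hypersurface. Each component of an overlap meets the outer side, so the extensions agree by UC. Compactness now allows $\lambda$ to increase. ∎

### 5.3. The equation on the sphere

From now on $r=r_k$. Put $n=d/2-1>0$. Identify the spherical harmonics of degree $m$ on $\mathbb S=S^{d-1}$ with homogeneous harmonic polynomials, and let $\mathsf m$ be the degree operator. Use the inner product and norms
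$$(v,w)=\int_{\mathbb S}((\mathsf m+n)v)\cdot\overline w,\qquad|w|^2=(w,w),\qquad|w|_t=|(1+\mathsf m)^tw|.$$

The operator $D_j=\partial_{z_j}$ lowers the degree. By the divergence theorem, its adjoint is given on degree $m$ by
$$C_jp=2(m+n)z_jp-|z|^2\partial_jp .$$
Put $M_{jl}=z_l\partial_j-z_j\partial_l$, which is skew-adjoint. Direct calculation gives $\sum D_j^2=\sum C_j^2=0$. On degree $m$ it gives
$$[D_j,C_l]=2(m+n)\delta_{jl}+2M_{jl},\tag{5.4}$$
$$\sum_{j<l}|M_{jl}p|^2=m(m+2n)|p|^2,\qquad\sum_j|D_jp|^2=2m(m+n-1)|p|^2.\tag{5.5}$$

Write $\Psi^i$ for the classical pseudodifferential operators of order $i$ on $\mathbb S$. The operators $\mathsf m,D_j,C_j$ belong to $\Psi^1$ and have scalar principal symbols.

For a $P_1$-solution $u$ near the ellipsoid $|z|\le1$, put
$$V(y,z)=u(y+r(y)\mathsf e(y)z),\qquad v(y)=V(y,\cdot)|_{\mathbb S}.$$
By Lemma 8, the cutoff in (4.2) can be supported in $|z|<0.9$. Composing (4.2) with the Poisson operator of the ellipsoid gives
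$$Tu(y)=(v(y),w(y))\tag{5.6}$$
with $w$ smooth on $Y\times\mathbb S$. There is one $\mathbb C^N$-valued density for each component of $Tu$, and we suppress this index.

Write $\psi_j=e_j\psi$. The chain rule gives
$$e_jV=r^{-1}\partial_{z_j}V-\psi_j\,z\cdot\partial_zV+\big(\mathsf e^{-1}(e_j\mathsf e)z\big)\cdot\partial_zV.$$
The equation for $V$ in the unit ball depends smoothly on $(\delta,y,r)$. It is Laplace's equation if $\delta=0$ or $r=0$. Hence
$$\partial_{z_j}V|_{\mathbb S}=(D_j+\delta r D_j')v,$$
where $D_j'$ is a smooth family in $\Psi^1$ with scalar principal symbols. It follows that
$$e_jv=(r^{-1}D_j-\psi_j\mathsf m+Z_j)v.$$
Here $Z_j$ has scalar principal symbol, and it and its $y$-derivatives are $O(\delta)$ in $\Psi^1$.

Put $\theta=1/40$ and $W=r^\theta w$, and define
$$B_j=e_j-(\mathsf m-\theta)\psi_j,\qquad\mathcal D_j=r^{-1}C_j+B_j+Z_j^*,\qquad\mathcal P=\frac r2\sum(\delta_{jl}+h_{jl})\mathcal D_j\mathcal D_l .$$
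Apply $P_2$ to (5.6). The traces $v(y)$ are dense, as one sees by solving Dirichlet problems on slightly larger ellipsoids. The lower-order coefficients of $P_2$ are bounded by $1$ for small $\delta$. We therefore obtain
$$\mathcal PW+\mathcal LW=0,\tag{5.7}$$
where $\mathcal L$ is a combination of the $r\mathcal D_j$ and $r$ with bounded matrix coefficients. In particular $|\mathcal LU|\le C(|U|_1+r|\nabla U|)$, where $\nabla U=(e_jU)_j$.

Since $[\mathsf m,C_j]=C_j$ and $e_j(r^{-1})=\psi_jr^{-1}$, the operator $B_j$ commutes with $r^{-1}C_j$. Using $\sum C_j^2=0$, we find
$$\mathcal P=\mathcal P_0+R_1+R_2,\qquad\mathcal P_0=\sum C_jB_j,$$
$$R_1=\tfrac12\sum(C_jZ_j^*+Z_j^*C_j),\qquad R_2=\tfrac r2\sum(B_j+Z_j^*)^2+\tfrac r2\sum h_{jl}\mathcal D_j\mathcal D_l .$$
The operator $R_1$ is $O(\delta)$ in $\Psi^2$. By $(H_k)$ and (5.1), $R_2$ has the form
$$R_2=\varrho^{jl}\partial_{y_j}\partial_{y_l}+\Psi^1\partial_y+\Psi^2,\tag{5.8}$$
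where the $\varrho^{jl}(y)$ are real scalars and all coefficients are $O(r^{1/3})$. Both bounds hold with five $y$-derivatives, and all the displayed coefficients have scalar principal symbols.

### 5.4. The uniform estimate

Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ denote the norm and inner product integrated over $Y$. Put
$$\|U\|_X^2=\int_Y\big(q\,|U|_{3/2}^2+q^{-1}|\nabla U|_{1/2}^2\big)\,dy .$$

**Lemma 9.** For large $A$ and small $\delta$, $(H_k)$ implies
$$\|U\|_X\le C\|(\mathcal P+\mathcal L)U\|,\qquad U\in C_c^\infty(Y\times\mathbb S),$$
with $C$ independent of $k$ and $\delta$.

*Proof.* **The model operator.** Put
$$\mathcal Q_0=\sum D_jB_j^*=\mathcal P_0^*-\sum\psi_jD_j .$$
We first prove
$$\|\mathcal P_0U\|^2-\|\mathcal Q_0U\|^2\ge c\|U\|_X^2.\tag{5.9}$$

The operator $\mathcal P_0$ raises degrees by one and $\mathcal Q_0$ lowers them by one. So we may assume that $U$ has a single degree $m$, and write $B_j=e_j-\mu\psi_j$ with the number $\mu=m-\theta$. The left side of (5.9) then equals
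$$\sum_{j,l}\langle[D_j,C_l]B_lU,B_jU\rangle+\sum_{j,l}\langle[B_j^*,B_l]D_jU,D_lU\rangle.\tag{5.10}$$

We compute as if the $e_j$ commuted and were skew-adjoint. The resulting errors are at most
$$C\delta\int(1+m)^2\big(|\nabla U|+q|U|\big)|U|\le C\delta\|U\|_X^2 .$$
With this convention $[B_j^*,B_l]=2\mu\psi_{jl}$, and
$$\sum_j\|B_jU\|^2=\int|\nabla U|^2+\Big(\mu^2|\nabla\psi|^2+\mu\sum_j\psi_{jj}\Big)|U|^2 .$$

In $\sum\langle M_{jl}B_lU,B_jU\rangle$, antisymmetry removes the term with two factors of $\nabla\psi$. After integration by parts, it also removes the term with two derivatives of $U$. By (5.5) and $m(m+2n)\le(m+n)^2$, the remaining terms have absolute value at most
$$2|\mu|(m+n)\int|\nabla\psi|\,|U|\,|\nabla U| .$$

For $m\ge1$, it follows from (5.1), (5.4) and (5.5) that (5.10) is at least
$$2(m+n)\int\big(|\nabla U|-\mu|\nabla\psi||U|\big)^2+c\,m^3\int q|U|^2 .$$
This controls $\|U\|_X^2$, because $|\nabla\psi|\asymp q\ge1$.

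For $m=0$, (5.10) equals
$$2n\int|\nabla U|^2+\Big(\theta^2|\nabla\psi|^2-\theta\sum_j\psi_{jj}\Big)|U|^2 .$$
By (5.2), this controls $\|U\|_X^2$ for large $A$. Absorbing the frame errors proves (5.9).

**The perturbation.** Put $R=R_1+R_2$. Expanding the squares gives
$$\|\mathcal PU\|^2-\|(\mathcal Q_0+R^*)U\|^2=\|\mathcal P_0U\|^2-\|\mathcal Q_0U\|^2+\operatorname{Re}\langle\mathcal EU,U\rangle,$$
$$\mathcal E=2[\mathcal P_0^*,R]+2R\sum\psi_jD_j+[R^*-R,R].$$

We have $\mathcal P_0^*=O(1)\Psi^1\partial_y+O(q)\Psi^2$, with scalar principal symbols. Commutators of operators with scalar principal symbols lose one order on $\mathbb S$. Moreover, $R^*-R$ contains no second $y$-derivative, because the $\varrho^{jl}$ are real. Therefore
$$\mathcal E=O(\delta)\Psi^2\partial_y+O(\delta q)\Psi^3+O(r^{1/4})\big(\Psi^1\partial_y^2+\Psi^2\partial_y+\Psi^3\big).$$
The last group collects all terms involving $R_2$. Its coefficients obey the same bound after one $y$-derivative. Integrating by parts once in the $\partial_y^2$ term and using Sobolev continuity on $\mathbb S$, we get
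$$|\langle\mathcal EU,U\rangle|\le C\big(\delta+\sup_Yq\,r^{1/4}\big)\|U\|_X^2 .$$

For large $A$ and small $\delta$ this is absorbed by (5.9). Finally, $\|\mathcal LU\|\le CA^{-1/2}\|U\|_X$ is absorbed as well. ∎

Apply Lemma 9 to $U=\chi W$, where $\chi=1$ on $Y_1=\{1/2\le|y|\le1.01\}$ and $\chi$ is supported in $\{1/3<|y|<1.02\}$. By (5.7), the right side is $C\|[\mathcal P+\mathcal L,\chi]W\|$. We bound this on the two parts of $\operatorname{supp}d\chi$.

- Where $|y|\le1/2$, the functions $\psi$ are bounded in $C^\infty$ independently of $k$. There $w$ comes from the uniformly bounded kernel of §4.
- Where $|y|\ge1.01$, $w$ represents the functional $v\mapsto V(y,0)$. This density is smooth in $(\delta,y,r)$ down to $r=0$.

On both parts, $|W|_1$ and $r|\nabla W|$ are bounded, and these control the commutator. Hence
$$\int_{Y_1}r_k^{2\theta}|w|^2\,dy\le C_A,\tag{5.11}$$
with $C_A$ independent of $k$ and of small $\delta$.

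## 6. Proof of Theorem 7

Constants may now depend on $A$, but not on $k$ or on small $\delta$. Assume $(H_k)$. Put $\mathsf a=a^l\partial_l$. For $p$ in a fixed basis of the harmonic polynomials of degree at most two, put
$$\varepsilon_p=Tu_p-u_p-\mathsf au_p .$$

A solution bounded in $C^2$ that vanishes to order $i\in\{1,2\}$ at $y$ has $|v(y)|\le Cr^i$. Apply (5.6) and (4.3) to the solutions $u_p$, with $p$ affine, that vanish at $y$. Then apply them to $u_p-u_{p'}$, where $p'$ is affine and is chosen to cancel the 1-jet at $y$. This gives
$$|a^l(y)|\le Cr|w(y)|,\qquad|\varepsilon_p(y)|\le Cr^2|w(y)|.\tag{6.1}$$

**Interpolation.** The functions $a^l$ and $\varepsilon_p$ do not depend on $k$ and are uniformly bounded in $C^\infty$. On a ball of radius $\varrho$ about $y$, for any $L>|\beta|$,
$$|\partial^\beta f(y)|\le C\varrho^{-|\beta|-d/2}\|f\|_{L^2}+C_L\varrho^{L-|\beta|}\|f\|_{C^L}.$$
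Take $y\in Y_2=\{3/4\le|y|\le1\}$ and $\varrho=r(y)^{\theta/(10+d)}/200$. The ball lies in $Y_1$. By (5.1), for large $A$, $r$ is comparable to $r(y)$ on it. Taking $L$ large and using (5.11) and (6.1), we obtain on $Y_2$, with ten derivatives,
$$a^l=O(r^{0.95}),\qquad\varepsilon_p=O(r^{1.95}).\tag{6.2}$$

**Recovering coefficients.** Call a second-order matrix operator *trace-free* if the contraction of its second-order coefficients with $g_1$ vanishes. When $\delta=0$, a trace-free operator that annihilates all harmonic polynomials of degree at most two at a point has zero coefficients there. By perturbation, for small $\delta$ the coefficients of a trace-free operator are linear combinations of its values on the $u_p$, with multipliers bounded in $C^\infty$. The same is true with $Tu_p$ in place of $u_p$.

The difference $\dot P=P_2-P_1$ is trace-free, and $\dot P\,Tu_p=-P_1(Tu_p-u_p)$. So on $Y_2$, with eight derivatives,
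$$\text{all coefficients of }\dot P\text{ are }O(r^{0.95}).\tag{6.3}$$

**The trace cancellation.** Expanding $P_2Tu_p=0$ gives
$$(\dot P+[P_1,\mathsf a])u_p=-\dot P\,\mathsf au_p-P_2\varepsilon_p=O(r^{1.9}).$$
The commutator has order two. With $g$ and $b$ the coefficients of $P_1$, its principal part is
$$2g^{ij}(\partial_ia^l)\,\partial_j\partial_l-a^l(\partial_lg^{ij})\,\partial_i\partial_j+[b^j,a^l]\,\partial_j\partial_l .$$
By (4.3), and because matrix commutators are traceless, $\operatorname{Re}\operatorname{tr}$ annihilates each of these coefficients.

Choose the matrix function $\Theta$ so that $\dot P+[P_1,\mathsf a]-\Theta P_1$ is trace-free. Then $\operatorname{Re}\operatorname{tr}\Theta=0$. Since $P_1u_p=0$, all coefficients of this operator are $O(r^{1.9})$. Applying $\operatorname{Re}\operatorname{tr}$ to its principal part gives $Nh$. Thus
$$|\partial^\beta h|\le C_*r_k^{1.9}\quad\text{on }Y_2,\qquad|\beta|\le5.\tag{6.4}$$

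**Induction.** Choose $r_*>0$ with $r_*\le e^{-6A}$, $r_*\le\inf_Yr_{10}$ and $C_*r_*^{0.1}\le1$. Since $C_*$ is independent of $\delta$, we may now fix $\delta$ so small that $|\partial^\beta h|\le r_*^{1.8}$ on $Y$ for $|\beta|\le5$. Then $(H_{10})$ holds.

Assume $(H_k)$ with $k\ge10$. Where $r_k\ge r_*$, the choice of $\delta$ gives $|\partial^\beta h|\le r_k^{1.8}$. Where $r_k<r_*$ we have $|y|>0.9$. There the same bound follows from (6.4), or from $h=0$ if $|y|>1$. By (5.3), $r_k^{1.8}\le r_{k+1}^{3/2}$, so $(H_{k+1})$ holds.

Hence (6.3) holds for every $k\ge10$. Letting $k\to\infty$ gives $P_1=P_2$ on $Y\cap\{s>1\}$, a neighbourhood of $o$. The normalization in §4.3 was the identity on $|y|>1$. Undoing it, the inversion and the dilation proves Theorem 7. ∎

## 7. Proof of Theorem 1

### 7.1. Boundary jets

We follow the symbol method of [LeU] and [DKSU, §8]. In boundary normal coordinates write $g=dt^2+\mathsf h(x',t)$. For $k\ge1$, multiplying $g$ by $e^{2\mu(x')t^k}$ changes $\mathsf h$, in the new normal coordinates, by $2\mu t^k\mathsf h+O(t^{k+1})$. By Borel's lemma, we may therefore multiply each $P_j$ by a positive function equal to $1$ on the boundary so that $\partial_t\det\mathsf h_j=O(t^\infty)$.

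Choose frames along the normal geodesics that remove the $\partial_t$ term. Then
$$P=\partial_t^2+\mathsf h^{ab}\partial_a\partial_b+b^a\partial_a+c,\qquad\mathcal N=-\partial_t+\beta,$$
with tangential indices. Modulo smoothing operators, $\Lambda=L(0)+\beta$. Here $L(t)$ has principal symbol $|\xi|I$, and $L^2-\partial_tL$ has symbol $|\xi|^2-ib\cdot\xi-c$. In particular $\mathsf h_1=\mathsf h_2$ on $\Gamma$.

Let a dot denote the difference of the two systems. Suppose inductively that, up to higher powers of $t$,
$$\dot{\mathsf h}^{ab}=\frac{t^k}{k!}h_k^{ab},\qquad\dot b=\frac{t^{k-1}}{(k-1)!}b_k,\qquad\dot c=\frac{t^{k-2}}{(k-2)!}c_k .$$
For $k=1$, omit the last condition and put $c_1=-\dot\beta$.

Give $t^i$ times a symbol homogeneous of degree $l$ the weight $l-i$. On the top-weight part of $\dot L$, the map $\dot L\mapsto L_2\dot L+\dot LL_1-\partial_t\dot L$ acts as $2|\xi|-\partial_t$. This is invertible on polynomials in $t$. Hence the symbol of $\dot\Lambda$ of degree $1-k$ is, on $|\xi|=1$,
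$$2^{1-k}\big(\tfrac14h_k(\xi,\xi)-\tfrac i2b_k\cdot\xi-c_k\big).$$

Our normalization makes $h_k$ trace-free. So the three terms are spherical harmonics of different degrees, and all vanish. By induction, $P_1$ and $P_2$ have the same Taylor series on $\Gamma$, and $\mathcal N_1=\mathcal N_2$ there.

### 7.2. A common cap

Take a nonzero $0\le\varsigma\in C_c^\infty(\Gamma)$. Extend both manifolds to $t\ge-\varsigma(x')$, using the same coefficients for $t<0$. Call the extensions $M_j'$ and the common open cap $\mathcal C$. After multiplying $\varsigma$ by a small constant, both Dirichlet problems remain invertible. Let $G_j$ be their inverses.

For $f\in C_c^\infty(\mathcal C)$, the trace $\phi$ of $G_1f$ on $\partial M_1$ belongs to $C_c^\infty(\Gamma)$. The solutions $u_1^\phi$ and $u_2^\phi$ have the same Cauchy data on $\Gamma$, hence the same Taylor series there. Gluing $G_1f$ on $\mathcal C$ to $u_2^\phi$ on $M_2$ therefore produces $G_2f$. Thus $G_1f=G_2f$ on $\mathcal C$.

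### 7.3. Matching the interiors

Fix a ball $O\Subset\mathcal C$. All sources $f$ below belong to $C_c^\infty(O)$. Call an interior point of $M_2'$ *matched* if near it there is a local equivalence $J$, into the interior of $M_1'$, with $G_2f=JG_1f$ for all $f$.

By Lemma 4(a), these local equivalences are unique, and distinct matched points have distinct images. They therefore glue. Every point of $\mathcal C$ is matched by the identity. Let $\mathcal U$ be the component of the matched set that contains $O$.

On test sections supported in $\mathcal U$, we have
$$G_2=JG_1J^{-1}\gamma^{-1}\quad\text{in }\mathcal U.\tag{7.1}$$
Indeed, the difference evaluated at a fixed point is a distribution on $\mathcal U$. It is annihilated by $P_2^t$ and vanishes on $O$, so it is zero by UC.

**Ratios of solutions.** Let $\Phi_j$ be the $N$-tuple of sections obtained by applying $G_j$ to a common $N$-tuple of sources. Given finitely many points of the two manifolds, we can arrange that $\Phi_j$ is invertible at the interior ones and $\partial_\nu\Phi_j$ is invertible at the boundary ones. Each condition is attainable by Lemma 4. Each is the nonvanishing of a polynomial in the sources, so they can be met simultaneously. We use this remark again below.

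Near the chosen points put
$$v_j^f=\Phi_j^{-1}G_jf,\qquad\Xi_j^f=\operatorname{Re}\,(v_j^f)_1,$$
where the subscript $1$ denotes the first component. Then $\Xi_2^f=\Xi_1^f\circ F$ at matched points where both sides are defined.

The $v_j^f$ are smooth up to the boundary. By Lemma 4, their 1-jets at interior points and their finite tangential jets at boundary points are arbitrary. Near a boundary point, $P\Phi=P(\Phi v)=0$ gives
$$t\,g^{ab}\partial_a\partial_bv+2\partial_tv+t\,\tilde b^a\partial_av=0$$
with smooth matrices $\tilde b^a$. Consequently
$$\partial_tv=0\ \text{ on the boundary},\qquad3\partial_t^2v+\Delta_{\mathsf h}v=0\ \text{ at boundary points where }dv=0.\tag{7.2}$$

**There is no interior frontier.** Suppose $\mathcal U$ is not the whole interior. Then some coordinate ball in $\mathcal U$ touches an interior point $p\notin\mathcal U$. Let $p'$ be a limit point of $F(y)$ as $y\to p$ in $\mathcal U$.

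Suppose first that $p'$ is a boundary point. Choose $d$ sources so that $\Xi_2=(\Xi_2^{f_1},\dots,\Xi_2^{f_d})$ is a chart at $p$ and $d\Xi_1(p')\ne0$. Since $F$ is conformal and $\Xi_2=\Xi_1\circ F$, the singular values of $d\Xi_1(F(y))$ have bounded ratios. But $d\Xi_1(p')$ is nonzero, and it is singular by (7.2). This is a contradiction.

So $p'$ is interior. It is the only limit point, because the functions $\Xi_1^f$ separate interior points. Choose the sources so that $\Xi_2$ is a chart at $p$ and $\Xi_1$ is a chart at $p'$. Then
$$F=\Xi_1^{-1}\circ\Xi_2,\qquad\kappa=\Phi_2(\Phi_1\circ F)^{-1}$$
extend smoothly and invertibly across $p$. So does $\gamma=d^{-1}\operatorname{tr}_{g_2}F^*g_1$.

Transport $P_1$ and $G_1$ by these extensions, and flatten the boundary of the touching ball. By (7.1), Theorem 7 applies. It gives a local equivalence $J'$ near $p$ that equals $J$ on an open set accumulating at $p$.

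We have $p\notin\overline O$. Also $p'\notin\overline O$, since otherwise $G_2f(p)=\kappa(p)G_2f(p')$ for all $f$, contrary to Lemma 4(a). So $G_2f-J'G_1f$ solves $P_2u=0$ on a fixed ball about $p$, and it vanishes by UC. Thus $p$ is matched, which is a contradiction.

Every interior point of $M_2'$ is therefore matched. By symmetry, $F$ is a diffeomorphism of the interiors.

### 7.4. The boundary

Let $p\in\partial M_2'$. All limit points of $F$ at $p$ lie on $\partial M_1'$. There is only one, $p'$, because the $\Xi_1^f$ separate boundary points. The same holds for $F^{-1}$, so $F$ extends to a homeomorphism.

Choose $d-1$ sources whose functions $\Xi_j'$ are boundary coordinates at both $p$ and $p'$. By (7.2), for one further suitably chosen source we have
$$\Xi_j^{f}=\varphi_j(\Xi_j')\pm t_j^2,$$
where $\varphi_j$ is smooth and $t_j$ is a smooth boundary defining function. Restricting to the boundary gives $\varphi_1=\varphi_2$, and then $t_2=t_1\circ F$.

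So $F$ is the identity in the charts $(\Xi_j',t_j)$. Each $\Phi_j$ is $t_j$ times a smooth invertible matrix. Hence $\kappa$ is smooth and invertible up to the boundary, and $\gamma$ is smooth and positive.

The equivalence is the identity on $\mathcal C$. It therefore restricts to an equivalence of the original systems fixing $\{\varsigma>0\}$.

Finally, an equivalence fixing a nonempty open set $\Gamma'\subset\Gamma$ satisfies $Ju_1^\phi=u_2^\phi$ for all $\phi\in C_c^\infty(\Gamma')$. By Lemma 4(a), it is unique. Letting the sets $\{\varsigma>0\}$ increase to $\Gamma$ completes the proof. ∎

## 8. Evolution equations

**Proof of Theorem 2.** Solutions grow at most exponentially in time. After Laplace transformation, the Dirichlet-to-Neumann maps of $P_j-z^2-z\sigma_j$ agree on $\Gamma$ for large real $z$. Only this fact is used below.

By the analytic Fredholm theorem, both Dirichlet problems are invertible and the maps agree for all $z$ outside a discrete set. Choose a real $z_0$ so that $z_0+\mathbb Z$ avoids that set. On $M_j\times S^1$, with angular variable $s$, put
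$$\widetilde P_j=P_j-(z_0-i\partial_s)^2-\sigma_j(z_0-i\partial_s).$$
These operators are of Laplace type for the metrics $g_j+ds^2$, in dimension at least three. By Fourier series and the vanishing of the index, their Dirichlet problems are invertible. Their maps agree on $\Gamma\times S^1$.

Theorem 1 gives an equivalence $(\widetilde F,\widetilde\kappa,\widetilde\gamma)$. By uniqueness it commutes with rotations. So the conformal map $\widetilde F$ preserves the unit field $\partial_s$, and hence $\widetilde\gamma=1$ and $\widetilde F^*ds=ds$. Since $\widetilde F$ fixes $\Gamma\times S^1$, it follows that $\widetilde F(y,s)=(F(y),s)$ and $\widetilde\kappa=\kappa(y)$.

Applying the equivalence to $e^{iks}u$ for two values of $k$ gives $P_2J=JP_1$ and $\sigma_2J=J\sigma_1$. ∎

**Proof of Theorem 3.** Let $\Lambda(\mu)$ be the map of $P-\mu$. In any sector $|\arg\mu|\le\vartheta<\pi$, for large $|\mu|$, the Dirichlet resolvent is uniformly bounded from $L^2$ to $H^2$. Hence $\|\Lambda(\mu)\|_{H^{3/2}\to L^2}\le C|\mu|$.

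As in [KLLY], solutions are defined through the Laplace transform. The measured response to $\zeta_k\eta_k$ is
$$Y_k(t)=\frac1{2\pi i}\int_{\operatorname{Re}z=z_1}e^{zt}\,\widehat\zeta_k(z)\,m\Lambda(z^\alpha)\eta_k\,dz,\qquad z_1\text{ large}.$$
It vanishes for $t\le t_{2k-2}$. Since $\alpha<2$, for $t>t_{2k-1}$ the ends of the contour can be bent into the left half-plane. So $Y_k$ is real analytic on $(t_{2k-1},\infty)$.

On $(0,t_{2k})$ the measurement is $Y_1+\dots+Y_k$. By induction and analyticity, each $Y_k$ is the same for the two systems at all times. Since $\widehat\zeta_k(z)>0$ for real $z$ and the $\eta_k$ have dense span,
$$m_1\Lambda_1(z^{\alpha_1})=m_2\Lambda_2(z^{\alpha_2})\qquad\text{for large }z>0.\tag{8.1}$$

For fixed $\phi$, the section $e^{-\sqrt\mu\,\operatorname{dist}(x,\partial M)}\phi(x')$, cut off to a collar, solves $(P-\mu)u=0$ with an $L^2$ error $O(\mu^{1/4})$. The resolvent bound then gives
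$$\Lambda(\mu)\phi=\sqrt\mu\,\phi+O(\mu^{1/4})\quad\text{in }L^2 .$$
So (8.1) forces $\alpha_1=\alpha_2$ and $m_1=m_2$. Thus $\Lambda_1(z^2)=\Lambda_2(z^2)$ for large $z$, and the preceding proof applies with $\sigma_j=0$. ∎

**The equation of [KLLY].** On a fixed smooth bounded connected domain in $\mathbb R^d$, $d\ge2$, consider
$$\rho\,\partial_t^\alpha u-\operatorname{div}(a\nabla u)+\mathbf B\cdot\nabla u+cu=0,\qquad\rho,a>0.$$
Here $g=(\rho/a)\,dx^2$, and the measured flux is $m\,\partial_\nu u$ with $m=\sqrt{a\rho}$.

The map $F$ of Theorem 3 is a conformal self-map of the domain fixing $\Gamma$. It is therefore the identity, by Liouville's theorem if $d\ge3$ and by holomorphy if $d=2$. So one measurement on any patch determines $\alpha$, the function $a\rho$ on $\Gamma$, and the operator
$$P=\rho^{-1}(\operatorname{div}a\nabla-\mathbf B\cdot\nabla-c)$$
up to $P\mapsto\kappa P\kappa^{-1}$, where $\kappa=1$ and $\partial_\nu\kappa=0$ on $\Gamma$. Nothing more can be determined.

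If $c_1=c_2=0$, then $\kappa$ and $1$ both solve $P_2u=0$ with the same Cauchy data on $\Gamma$, so $\kappa=1$. In particular, for $a=1$ and $c=0$, the triple $(\alpha,\rho,\mathbf B)$ is determined by one measurement on an arbitrarily small patch.
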